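# Stable packets of discrete series for the inner forms of classical groups; their Langlands and Fargues–Scholze parameters

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Since the work of Mœglin [Mo], twisted endoscopy is known to classify by discrete Langlands parameters the stable packets of discrete series of the quasi-split $p$-adic groups $Sp(2n)$, $SO(n)$, $U(n)$ and $GSpin(n)$. For $SO(2n)$ and $GSpin(2n)$, only the orbits under the outer automorphism are classified. Fargues and Scholze [FS] have since attached a semisimple parameter $\lambda_\pi$ to every irreducible representation $\pi$ of every reductive group.

We show that the two constructions agree for all of Mœglin's groups, over every $p$-adic field. We deduce her classification for **all inner forms** and **without the outer automorphism**. Precisely, the discrete series with $\lambda_\pi=\varphi^{ss}$ form exactly one stable packet for each discrete parameter $\varphi$, and these packets partition the discrete series (Theorem 11). We also attach a canonical discrete parameter to every discrete series of every reductive group of classical type. For $GSp(2n)$, this removes the ambiguity by quadratic twists in the parametrization of Xu's packets.

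The closest earlier result is due to Daniels, van Hoften, Kim and Zhang [DHKZ], after Hamann [Ham], Bertoloni Meli–Hamann–Nguyen [BHN] and Peng [Pe]. They prove the agreement for the inner forms of $U(n)$, $SO(2n+1)$ and $GSp(4)$, and for the pure inner forms of $SO(2n)$. In the last case they remove the outer automorphism, following Peng; a non-canonical way of doing so is in [A2, §8.4]. Their proof uses Shimura varieties and the global endoscopic classification. They point out that it fails for $GSp(2n)$, $n\ge3$, where the Shimura variety sees only the spin representation. Their theorem does not cover $Sp(2n)$ for $n\geq 3$, the general spin groups, or the quaternionic inner forms of $Sp(2n)$ and $SO(2n)$. In other directions, Varma [Va] has studied the transfer of stable packets to inner forms, and Cotner and Feng [CF] study $\lambda_\pi$ for Yu's supercuspidal representations.

Apart from what it takes from [Mo] and [A1], our proof is local. It has two parts.

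The first part concerns any reductive group without factors $G_2$, $F_4$, $E_8$. It shows that the parameter of a discrete series cannot split into pieces that no monodromy operator could link (Theorem 7). For this we integrate a Chern class over the curve on which the leg of a Hecke operator moves. This gives a "degree" operator on sheaves, which Hecke operators shift. The character formula of Hansen, Kaletha and Weinstein [HKW] forbids such a shift for a discrete series. The action of Chern classes on the Satake category goes back to Ginzburg [Gi]. Commutators supported on the diagonal of a curve are familiar from degenerate affine Hecke algebras, and occur for global shtukas in [LW].

In the second part, Mœglin's reducibility points produce discrete series of larger groups. Applied to these, Theorem 7 forces each constituent of a cuspidal parameter to occur in $\lambda_\pi$, and counting dimensions concludes. The reduction to cuspidal parameters is that of [DHKZ]. It rests on a stability property due to Fu [Fu], Kazhdan–Varshavsky [KV] and Hansen [Ha]. The idea of separating the two halves of an orbit by $\lambda_\pi$ is Peng's.

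We do not parametrize the members of a packet, and we do not compute the coefficients of the unstable endoscopic identities. The twisted spectral transfer assumed in [Mo] is in [MW, XI]. Only Corollary 13 depends on the classification of [A2].

## 2. Notation and general properties

### 2.1 The groups

Let $F$ be a finite extension of $\mathbb Q_p$, with absolute Galois group $\Gamma$. Fix $\ell\ne p$ and $\overline{\mathbb Q}_\ell\simeq\mathbb C$, and take $\sqrt q>0$.

The *groups of the list* are the quasi-split groups $Sp(2n)$, $SO(n)$, $GSpin(n)$ and $U(n,E/F)$, the split forms of $SO(2)$ and $GSpin(2)$ being excluded. We put $E=F$ outside the unitary case. We write $\epsilon$ for the outer automorphism of $SO(2n)$ or $GSpin(2n)$ coming from the full orthogonal group, and also for its dual. In the other cases $\epsilon=1$.

A parameter $\varphi$ of such a group has a standard representation $\mathrm{std}\,\varphi$ of $W_E\times SL(2,\mathbb C)$. It carries a nondegenerate form, which is a conjugate duality in the unitary case. Its similitude character $\nu$ is trivial except for $GSpin$, where it corresponds to the character of the central $GL(1)$. The pair $(\mathrm{std}\,\varphi,\nu)$ determines $\varphi$ up to $\epsilon$ ([GGP, Theorem 8.1]; the proof is the same with similitudes).

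We identify cuspidal representations of $GL(d,E)$ with irreducible representations $\tau$ of $W_E$. We write $\tau^*$ for $\tau^\vee\otimes\nu$, or for the conjugate dual if $E\ne F$.

### 2.2 The parameters

Let $G$ be any connected reductive group. A parameter $\varphi:W_F\times SL(2,\mathbb C)\to{}^LG$ is *discrete* if it is bounded on $W_F$ and its centralizer is finite modulo $Z(\hat G)^\Gamma$. Put
$$\varphi^{ss}(w)=\varphi\big(w,\mathrm{diag}(|w|^{1/2},|w|^{-1/2})\big).$$
For a semisimple parameter $\lambda$, put
$$\mathfrak n_\lambda=\{N\in\hat{\mathfrak g}:\ \mathrm{Ad}\,\lambda(w)N=|w|N\text{ for all }w\}.$$
A bounded $\varphi$ is determined up to conjugacy by $\lambda=\varphi^{ss}$. Indeed, by the representation theory of $\mathfrak{sl}_2$, its monodromy lies in the open orbit of $Z_{\hat G}(\lambda)$ on $\mathfrak n_\lambda$.

The map $\pi\mapsto\lambda_\pi$ is compatible with twists, central characters, products, Weil restriction and normalized parabolic induction. It is also compatible with pullback by morphisms inducing an isomorphism of adjoint groups [FS, IX.6, IX.7]. In particular $\lambda_{\pi^\epsilon}=\lambda_\pi^\epsilon$. For the inner forms of $GL(n)$ it is the usual semisimplified parameter [HKW, Theorem 1.0.3].

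### 2.3 Elliptic characters

We take central characters to be unitary. Let $\mathcal E_\lambda(G)$ be the span of the restrictions, to the strongly regular elliptic set, of the characters $\Theta_\pi$ with $\lambda_\pi=\lambda$. By the Langlands classification, the tempered $\pi$ suffice to span it.

The elliptic scalar product equals the Euler–Poincaré pairing $EP$, taken with fixed central character [SS, III.4]. Hence the spaces $\mathcal E_\lambda(G)$ are mutually orthogonal. The discrete series are orthonormal.

Let $P$ be the operator which averages a function over the conjugacy classes in each stable class. It is the orthogonal projection onto the stable functions.

Let $f$ be a virtual character and $x$ a regular elliptic element of the Lie algebra. For large $m$, the value $f(\exp p^{2m}x)$ is a polynomial in $p^m$. Its constant term $\gamma(f)$ is independent of $x$. For a discrete series, $\gamma(\Theta_\pi)$ is a fixed nonzero multiple of the formal degree $d(\pi)$ [HC]. The functional $\gamma$ is therefore unchanged by $P$, by $\epsilon$, and by the transport of stable functions between inner forms. In particular $P\Theta_\pi\neq0$, as in [Mo, 2.4].

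### 2.4 Mœglin's packets

Let $G$ be in the list. We use the following results of [Mo].

**(M1)** The discrete series are partitioned into nonempty finite $\epsilon$-stable sets $\tilde\Pi_\varphi$, indexed by the $\epsilon$-orbits of discrete parameters. Each carries a stable $\epsilon$-invariant virtual character $\Theta_\varphi$ with no zero coefficient. The $\Theta_\varphi$ form a basis of the stable $\epsilon$-invariant elliptic characters (4.5, 4.7, 6.3).

**(M2)** Suppose $\pi\in\tilde\Pi_\varphi$ is a subquotient of $\tau_1\times\dots\times\tau_k\rtimes\pi_0$, with the $\tau_i$ and $\pi_0\in\tilde\Pi_{\varphi_0}$ cuspidal. Then $\mathrm{std}\,\varphi^{ss}=\mathrm{std}\,\varphi_0^{ss}\oplus\bigoplus_i(\tau_i\oplus\tau_i^*)$ (4.5).

**(M3)** If $\varphi$ is nontrivial on $SL(2,\mathbb C)$, some member of $\tilde\Pi_\varphi$ is not cuspidal, because twisted transfer commutes with Jacquet modules (2.6).

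**(M4)** Suppose $\varphi$ is trivial on $SL(2,\mathbb C)$, so that $\mathrm{std}\,\varphi$ is a sum of distinct irreducible representations $\rho\simeq\rho^*$. Then each $\pi\in\tilde\Pi_\varphi$ is cuspidal, by (M2). For each such $\rho$, the representation $\rho|\cdot|\rtimes\pi$ is reducible and contains a discrete series (3.1, 3.2).

**(M5)** If $\varphi^\epsilon$ is conjugate to $\varphi$, each member of $\tilde\Pi_\varphi$ is $\epsilon$-invariant (the remark in 7.1).

### 2.5 Hecke operators

Let $G$ be arbitrary again, and let $\mathcal D$ be the category of compact objects of $D_{lis}(\mathrm{Bun}_G,\overline{\mathbb Q}_\ell)$. For $b$ basic, $j_b$ is the inclusion of the open stratum of $b$, and $j=j_1$.

Each $V\in\mathrm{Rep}(\hat G)$ gives a Hecke operator $T_V$. It is left and right adjoint to $T_{V^\vee}$, and it preserves compact objects and universally locally acyclic (ULA) objects [FS, IX.2]. Call an object *finite* if it is both compact and ULA. This means that it has finite support and stalks of finite length. For $B$ compact and $A$ ULA, $R\mathrm{Hom}(B,A)$ is finite-dimensional [FS, VII.7]. We write $\chi(B,A)$ for its Euler characteristic.

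Let $Z$ be the scheme of parameters. The spectral action [FS, X.1] is an action of $\mathrm{Perf}(Z/\hat G)$ on $\mathcal D$. Its restriction to the tautological bundles, with their actions of $W_F$, gives the Hecke operators with any number of legs. An invariant function $f$ on $Z$ acts on $j_!\pi$ and on $j_*\pi$ by $f(\lambda_\pi)$. It follows that all constituents of $j_b^*T_Vj_*\pi$ have parameter $\lambda_\pi$.

Suppose $V$ is irreducible and $T_V$ carries the neutral component of $\mathrm{Bun}_G$ to that of $b$. Let $g\in G_b(F)$ be strongly regular elliptic, with centralizer $T$. By [HKW, Theorem 6.5.2], the character of $j_b^*T_Vj_*\pi$ at $g$ is
$$\pm\sum_{\alpha\in X_*(T)}\dim V[\alpha]\;\Theta_\pi(g_\alpha).\tag{1}$$
Here $g_\alpha\in G(F)$ is the stable conjugate of $g$ whose invariant in $X_*(T)_\Gamma$ is the class of $\alpha$ (or of $-\alpha$, according to conventions). The sign depends only on $V$. It is $+$ if $V$ is a representation of the adjoint group $\hat G_{ad}$ of $\hat G$.

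In that last case $b=1$. The conjugacy classes in the stable class of $g$ form a torsor under a quotient of the finite group $X_*(T_{sc})_\Gamma$, and (1) is a convolution on this torsor. Its eigenvalues are the numbers $\mathrm{tr}(s|V)$, where $s\in\hat G_{ad}$ runs over the characters of that quotient. Since $T$ is elliptic, $X_*(T_{sc})_\Gamma$ is killed by the order of the image of $\Gamma$ in the automorphism group of the root system. So $s^m=1$ for an integer $m$ depending only on $G$. Extending (1) linearly to $R(\hat G_{ad})\otimes\mathbb C$, we obtain:

(2) The ideal $I$ of class functions vanishing on $\{s:s^m=1\}$ has finite codimension, and acts by zero on elliptic characters.

(3) A class function equal to $1$ at $s=1$, and to $0$ on the rest of this set, acts by $P$.

**Lemma 1.** *Suppose the center of $G$ is anisotropic. Let $A,B$ be finite, with $B$ supported on the neutral component. Then $\chi(B,A)=EP(j^*B,j^*A)=\chi(B,j_*j^*A)$.*

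The cone of $j_!j^*B\to B$ is a finite extension of shifts of objects $i_{b!}\sigma$, where $b$ is not basic and $\sigma$ is irreducible. The functor $i_{b!}$ of extension by zero preserves compact objects ([FS, VII.7]; see the introduction of [HHS]). Since $b$ is not basic, $G_b(F)$ has a nontrivial unramified homomorphism to $\mathbb Z$. So $\sigma$ is the cone of the endomorphism $t-1$ of the finitely generated representation $\sigma\otimes\mathbb C[t^{\pm1}]$. Hence $\chi(i_{b!}\sigma,A)=0$, and the lemma follows by adjunction. ∎

### 2.6 Properties of the stable projection

The next lemma is essentially in [Fu], [KV] and [Ha].

**Lemma 2.** *The operator $P$ preserves $\mathcal E_\lambda(G)$. If $G'$ is an inner form of $G$, transport of stable functions identifies $P\mathcal E_\lambda(G)$ with $P\mathcal E_\lambda(G')$.*

The first assertion follows from 2.5 (3).

For the second, recall that $G$ and $G'$ have the same elliptic stable classes. If the center is connected, then $G'=G_b$ for a basic $b$. Formula 2.5 (1) sends a stable function to $\pm\dim V$ times its transport. This gives one inclusion, and the other follows by symmetry.

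In general, take a $z$-embedding $G\subset G_z$ [Ka, §5.1]. The center of $G_z$ is connected, $G_z(F)=Z(G_z)(F)G(F)$, and the same holds for the corresponding embedding of $G'$. Irreducible representations thus extend and restrict irreducibly, and conjugacy and stable conjugacy are unchanged. The result for $G_z$ then gives the result for $G$. ∎

## 3. Chern classes and Hecke operators

### 3.1 The case of split groups

Fix a geometric point $\mathrm{Spd}\,C\to\mathrm{Div}^1$, with $C$ a completed algebraic closure of $F$. Put $X=\mathrm{Div}^1\times\mathrm{Spd}\,C$, with projection $p:X\to\mathrm{Spd}\,C$. Let $i$ be the section given by our point, and $x_0$ its image.

The map $p$ is proper and cohomologically smooth. Its dualizing complex is $\mathbb Z_\ell(1)[2]$, where the twist is by the roots of unity of the varying untilt. The group $H^2(X,\mathbb Z_\ell(1))$ is free of rank one on the class $[x_0]$. Evaluating the line bundle $\mathcal O(x_0)$ of the Fargues–Fontaine curve at the varying point $x\in X$ gives a line bundle whose Chern class is $[x_0]$ (see [FS, II.1] and [Fa, §3]).

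We work for the moment with $\ell$-adic étale sheaves. We omit the shifts and twists which normalize the Satake sheaves.

Suppose $G$ is split. Let $\mu,\mu'$ be minuscule cocharacters, possibly central, and let $V,V'$ be the corresponding representations of $\hat G$. A modification of type $\mu$ at $x$ of a $G$-bundle $\mathcal G$ determines a reduction of the fibre $\mathcal G|_x$ to a parabolic subgroup. Let $L$ be the line bundle attached to this reduction and to the character
$$\eta_\mu=\sum_{a}\langle a,\mu\rangle\, a,$$
where $a$ runs over the roots of $G$.

Let $Y\to X$ be the local Hecke stack for the divisor $x+x_0$. Let $Y_1$ classify chains $\mathcal G_0\dashrightarrow\mathcal G_1\dashrightarrow\mathcal G_2$ in which the first modification has type $\mu$ at $x$ and the second has type $\mu'$ at $x_0$. Let $Y_2$ classify the chains in the opposite order.

The two proper maps $Y_k\to Y$ are identified over $X-x_0$. This identification extends to the direct images of the constant sheaves. We call their common value $S$: it is the fusion product [FS, VI.9]. Cup product with the Chern class of $L$ on $Y_k$ defines
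$$c_k:S\to S(1)[2],\qquad k=1,2.$$

We keep the letter $i$ for its base changes. The difference $c_1-c_2$ vanishes over $X-x_0$. Since $S$ is ULA over $X$, we have $i^!S(1)[2]=i^*S$. Hence $c_1-c_2$ factors as
$$S\longrightarrow i_*i^*S\xrightarrow{\ \Omega\ }i_*i^*S\longrightarrow S(1)[2].\tag{1}$$
The outer arrows are restriction and the Gysin map. By the Satake equivalence, $\Omega$ gives an element of $\mathrm{End}_{\hat G}(V\otimes V')$.

Let $\mathsf C\in\hat{\mathfrak g}_{der}\otimes\hat{\mathfrak g}_{der}$ be the invariant tensor whose component in $\hat{\mathfrak t}\otimes\hat{\mathfrak t}$ is $\sum_a a\otimes a$. On each simple factor it is a nonzero multiple of the Casimir tensor.

**Proposition 3.** *We have $\Omega=\pm\mathsf C$, with a sign depending only on conventions.*

Trivialize $\mathcal G_0$, and take the direct image with compact supports along the semi-infinite orbit of total degree $\delta$. This turns $S$ into a shifted local system $S_\delta$ on $X$. Since constant terms are compatible with fusion [FS, VI.7, VI.9], there is a decomposition into local systems of rank one
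$$S_\delta=\bigoplus_{\alpha+\beta=\delta}V[\alpha]\otimes V'[\beta].$$
At $x_0$ it is the weight decomposition of $V\otimes V'$. A morphism $S\to S(1)[2]$ thus has a diagonal entry in $H^2(X,\mathbb Z_\ell(1))$ for each pair $(\alpha,\beta)$. For the morphism (1), this entry is $[x_0]$ times the corresponding diagonal entry of $\Omega$.

We compute the diagonal entries of $c_k$. Stratify the inverse image of the orbit in $Y_k$ according to the semi-infinite orbit containing $\mathcal G_1$. The strata are indexed by the pairs $(\alpha,\beta)$. Each is a tower of two fibrations in affine spaces over $X$, with a section formed by bundles for the maximal torus.

The stratification filters $S_\delta$ by local subsystems. These are sums of the lines above, because this is so over $X-x_0$. Cup product respects the filtration. So the diagonal entry of $c_k$ is the Chern class of $L$ on the stratum. As the fibres are acyclic, this class can be computed on the section.

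On the section, $L$ is obtained by applying $\eta_\alpha$ to the fibre at $x$ of the bundle being modified at $x$. For $k=1$ that bundle is trivial, and the class is $0$. For $k=2$ it is $\mathcal O(\pm\beta x_0)$, and the class is
$$\pm\langle\eta_\alpha,\beta\rangle[x_0]=\pm\sum_a\langle a,\alpha\rangle\langle a,\beta\rangle\,[x_0].$$
Thus $\Omega$ and $\pm\mathsf C$ have the same diagonal entries.

It remains to see that an invariant endomorphism $u$ of $V\otimes V'$ with zero diagonal is zero. Let $v\in V$ be a highest weight vector and $v^*\in V^\vee$ the dual lowest weight vector. The contraction of $u$ with $v\otimes v^*$ is an endomorphism of $V'$ which preserves the weight lines and has zero diagonal. So it is zero. Since $v\otimes v^*$ generates $V\otimes V^\vee$ under $\hat G$, we get $u=0$. ∎

### 3.2 The general case

In the rest of §3, $G$ has connected center and no factor of type $G_2$, $F_4$ or $E_8$. The minuscule representations of $\hat G$ are then jointly faithful and closed under duality. So they generate $\mathrm{Rep}(\hat G)$ under tensor products, sums and direct summands.

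Choose a finite $\Gamma$-stable set of dominant minuscule cocharacters $\mu$ such that $V=\bigoplus V_\mu$ is faithful on $\hat{\mathfrak g}_{der}$. The union of the corresponding Schubert cells is defined over $\mathrm{Div}^1$, and so is the line bundle $L$ on it. The normalized constant sheaf on this union makes $V$ a representation of ${}^LG$.

Let $V'$ be an irreducible minuscule representation of $\hat G$, placed at $x_0$. We define $S$, $c_1$, $c_2$ as before, and we choose a factorization 3.1 (1).

**Proposition 4.** *On $V\otimes V'=\bigoplus_\mu V_\mu\otimes V'$, the operator $\Omega$ is the sum of $\pm\mathsf C$ and of an operator which is scalar on each $V_\mu\otimes V'$.*

Let $F'/F$ be a finite Galois extension splitting $G$, and let $X'$ be the analogue of $X$ for $F'$. The finite étale map $X'\to X$ has a section $x\mapsto x'$ over an open neighbourhood $\mathcal U$ of $x_0$. The Galois conjugates of the divisor $x'+x_0'$ are pairwise disjoint, so its completion is identified with that of $x+x_0$. Over $\mathcal U$, all our objects are therefore identified with those of the split group $G_{F'}$. By Proposition 3, $\pm\mathsf C$ also gives a factorization 3.1 (1) over $\mathcal U$.

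Two factorizations over $\mathcal U$ differ by the residue at $x_0$ of an element of $\mathrm{Ext}^1(S,S(1))$ over $\mathcal U-x_0$. There, $S$ is a sum of constant sheaves on disjoint closed substacks indexed by $\mu$. The fibres of these substacks are classifying stacks of connected groups. This Ext group is therefore $\bigoplus_\mu H^1(\mathcal U-x_0,\mathbb Z_\ell(1))$, and the residues are scalar on each summand. ∎

### 3.3 The degree operator

A *flat section* is a $\hat G$-equivariant morphism $\omega:Z\to\hat{\mathfrak g}_{der}$ fixed by the tautological action of $W_F$. Through the spectral action it defines an endomorphism $\omega_{V'}$ of $T_{V'}A$, for all $V'\in\mathrm{Rep}(\hat G)$ and $A\in\mathcal D$.

**Theorem 5.** *Let $\omega$ be a flat section. There are endomorphisms $J_A$ of the objects $A\in\mathcal D$, commuting with morphisms and shifts, such that*
$$J_{T_{V'}A}=T_{V'}(J_A)+\omega_{V'}\quad\text{for all }V'\in\mathrm{Rep}(\hat G).\tag{1}$$

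Take $V$ as in 3.2. Let $T,T^\vee$ be the Hecke operators of $V,V^\vee$ at the varying point $x$. Let $T'$ be that of a minuscule $V'$ at $x_0$. They are endofunctors of $D_\blacksquare(\mathrm{Bun}_G\times X)$, linear over the sheaves on $X$.

They are defined by homological direct image $(\,\cdot\,)_\natural$, with the solid duals of our self-dual Satake sheaves as kernels [FS, IX.2]. Solid duality commutes with pullback and tensor product, and turns proper direct image into homological direct image [FS, VII.4, VII.5]. Dualizing does not change $\Omega$, which is scalar on each isotypic part of each $V_\mu\otimes V'$.

The Chern class of $L$ thus gives $c:T\to T(1)[2]$. Identify $TT'$ with $T'T$ by fusion. By 3.1 (1), the difference $cT'-T'c$ is, up to a fixed sign, the composite
$$TT'\longrightarrow i_\natural i^*TT'(1)[2]\xrightarrow{\ \Omega\ }i_\natural i^*TT'(1)[2]\longrightarrow TT'(1)[2].\tag{2}$$
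The outer arrows are defined naturally on all sheaves on $\mathrm{Bun}_G\times X$. Their composite is cup product with $[x_0]$.

Base change to $\mathrm{Spd}\,C$ does not alter $\mathcal D$ [FS, VII.7]. For $A,B\in\mathcal D$, the projection formula gives
$$\mathrm{Hom}(p^*A,p^*B(1)[2])=\mathrm{Hom}(A\otimes p_\natural\mathbb Z_\ell(-1)[-2],B).$$
The fundamental class of $X$, dual to the trace map, therefore defines a map $\int$ from this group to $\mathrm{Hom}(A,B)$. It is natural, it commutes with $T'$, and it sends $p^*f\cup[x_0]$ to $f$.

Let $\omega'$ be a flat section, to be chosen below. The map $u\mapsto\mathrm{tr}_V(\omega'u)$ is a $W_F$-equivariant morphism from the tautological bundle of $V\otimes V^\vee$ to the trivial bundle. It gives a morphism $t:TT^\vee p^*A\to p^*A$ defined over all of $X$. Define
$$a_A:\ p^*A\xrightarrow{\mathrm{coev}}TT^\vee p^*A\xrightarrow{\ c\ }TT^\vee p^*A(1)[2]\xrightarrow{\ t\ }p^*A(1)[2],\qquad J_A=\int a_A .$$
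This is natural in $A$ and does not involve $V'$.

We compare $a_{T'A}$ with $T'(a_A)$. The arrows $\mathrm{coev}$ and $t$ come from morphisms of vector bundles on $Z/\hat G$, where fusion is the exchange of tensor factors. So they commute with $T'$. After moving $T'$ between $T$ and $T^\vee$, the two composites differ only in their middle arrows, and the difference of these is (2).

The outer arrows of (2), being natural, commute with $\mathrm{coev}$ and $t$. Hence
$$a_{T'A}-T'(a_A)=p^*f\cup[x_0],$$
where $f$ is the endomorphism of $T'A$ given by $\pm\, t\circ\Omega\circ\mathrm{coev}$ at $x_0$. In other words, $f$ comes from the endomorphism $\pm(\mathrm{tr}_V\otimes1)\big((\omega'\otimes1)\Omega\big)$ of the bundle $V'$.

The scalars of Proposition 4 contribute nothing, since $\omega'$ has trace zero on each $V_\mu$. Write $\mathsf C=\sum y_r\otimes z_r$ and $\theta(y)=\pm\sum\mathrm{tr}_V(yy_r)z_r$. Then $f=\theta(\omega')_{V'}$.

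The map $\theta$ is a nonzero scalar on each simple factor. It commutes with ${}^LG$ and does not depend on $V'$. Taking $\omega'=\theta^{-1}(\omega)$ gives (1) for all minuscule $V'$.

Finally, (1) passes to tensor products because $\omega$ acts on them as a derivation. It passes to sums and direct summands by naturality. ∎

## 4. The Fargues–Scholze parameter of a discrete series

For a semisimple parameter $\lambda$, let $H_\lambda$ be the centralizer in $\hat G_{ad}$ of the image of $\lambda$ in $\hat G_{ad}\rtimes W_F$. It acts on $\mathfrak n_\lambda$.

### 4.1 A lemma on the space of parameters

Replace $Z$ by its connected component containing $\lambda$, which is affine of finite type. Sections are extended by zero to the other components. Let $\mathfrak m$ be the maximal ideal of $\lambda$ in $\mathcal Z=\mathcal O(Z)^{\hat G}$, and let $Z_\lambda\subset Z$ be the closed subscheme defined by $\mathfrak m$.

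**Lemma 6.** *Let $\xi$ be a cocharacter of the center of $H_\lambda$ acting trivially on $\mathfrak n_\lambda$, and let $O$ be the adjoint orbit of $d\xi$. There is a flat section $\omega$ whose restriction to $Z_\lambda$ factors through $O$.*

Put $\mathfrak u=[d\xi,\hat{\mathfrak g}]$. It is a semisimple representation of $W_F$. It contains neither $1$ nor $|\cdot|$, by the two hypotheses. Being self-dual, it does not contain $|\cdot|^{-1}$. Hence $H^0(W_F,\mathfrak u)=H^1(W_F,\mathfrak u)=0$.

Let $Z'\subset Z\times O$ be the closed subscheme of pairs $(\psi,y)$ such that $\psi(W_F)$ fixes $y$. Put $z'=(\lambda,d\xi)$.

The projection $Z'\to Z$ is étale at $z'$. Indeed, take a deformation of $\lambda$ over a small extension of Artin rings with kernel $\mathfrak i$, and a fixed point in $O$ modulo $\mathfrak i$. The lifts of this point form an affine space under $\mathfrak u\otimes\mathfrak i$, on which $W_F$ acts. By the vanishing above, exactly one lift is fixed.

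The orbit of $\lambda$ is closed. Its stabilizer fixes $d\xi$, so $z'$ has the same stabilizer and a closed orbit. Under these conditions Luna's fundamental lemma ([Lu]; [AHR] for schemes) applies. It says that $Z'/\!/\hat G\to Z/\!/\hat G$ is étale at the image of $z'$, and that near this point $Z'$ is the base change of $Z$.

So $Z'\to Z$ has an equivariant section after base change to the $\mathfrak m$-adic completion $\hat{\mathcal Z}$. This section is a $W_F$-invariant element of $\mathcal P\otimes_{\mathcal Z}\hat{\mathcal Z}$, where $\mathcal P=(\mathcal O(Z)\otimes\hat{\mathfrak g}_{der})^{\hat G}$.

The module $\mathcal P$ is finite over the noetherian ring $\mathcal Z$, so $W_F$-invariance amounts to finitely many linear equations. By flatness, our element lies in $\mathcal P^{W_F}\otimes\hat{\mathcal Z}$. It is therefore congruent modulo $\mathfrak m$ to some $\omega\in\mathcal P^{W_F}$. ∎

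### 4.2 The center of the centralizer

**Theorem 7.** *Let $G$ be a connected reductive group with no factor of type $G_2$, $F_4$ or $E_8$. Let $\pi$ be a discrete series of $G(F)$, and $\lambda=\lambda_\pi$. Then no nontrivial torus in the center of $H_\lambda$ acts trivially on $\mathfrak n_\lambda$.*

The statement involves only the image of $\lambda$ in $\hat G_{ad}\rtimes W_F$. We first change the center of $G$.

The center of $G_{sc}$ embeds in a product of groups $\mathrm{Res}_{F'/F}\mu_n$, and $\mu_n$ embeds in the norm one torus of an extension of $F'$ of degree $n$. So this center embeds in an anisotropic torus $T_0$. Put $G'=(G_{sc}\times T_0)/Z(G_{sc})$. A constituent of the pullback of $\pi$ to $G_{sc}(F)$ occurs in a discrete series of $G'(F)$. By 2.2 we may replace $G$ by $G'$. From now on the center of $G$ is connected and anisotropic.

Suppose there is a nontrivial cocharacter $\xi$ as in Lemma 6, and take $\omega$ as there. Let $M$ be the centralizer of $\xi$ in $\hat G_{ad}$, so that $O=\hat G_{ad}/M$. Put $A=j_!\pi$.

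Let $V_1,V_2\in\mathrm{Rep}(\hat G_{ad})$. An element of $\mathrm{Hom}_M(V_1,V_2)$ is the same as an equivariant map $O\to\mathrm{Hom}(V_1,V_2)$. Composing with $\omega$ gives an equivariant map on $Z_\lambda$. This lifts to an equivariant map on $Z$, uniquely modulo $\mathfrak m$. Since $\mathfrak m$ kills $A$, we obtain a well-defined morphism $T_{V_1}A\to T_{V_2}A$.

This construction respects composition, and tensor product with representations of $\hat G_{ad}$. Every representation of $M$ is a direct summand of a representation of $\hat G_{ad}$. Splitting idempotents, we get an additive functor $\Phi$ from $\mathrm{Rep}(M)$ to the finite objects of the homotopy category of $\mathcal D$, with
$$\Phi(\mathbf 1)=A,\qquad\Phi(V\otimes Q)\simeq T_V\Phi(Q).$$
It sends the endomorphism $d\xi$ of $V$ to $\omega_V$.

Define a linear form on $R(M)\otimes\mathbb C$ by $e(Q)=\chi(A,\Phi(Q))$. It has three properties.

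(a) $e(\mathbf 1)=EP(\pi,\pi)=1$, since $\pi$ is a discrete series.

(b) $e(Q)=0$ if $d\xi$ acts on $Q$ by a nonzero scalar. Indeed, the operator $J_A$ of Theorem 5 is a scalar, by Schur's lemma. For any $f:A\to T_VA[n]$, naturality and 3.3 (1) give $\omega_V\circ f=0$. But $\omega_V$ is a nonzero scalar on the summand $\Phi(Q)$. So $R\mathrm{Hom}(A,\Phi(Q))=0$.

(c) $e$ vanishes on the ideal generated by the ideal $I$ of 2.5 (2). Indeed, put $\sigma=j^*\Phi(Q)$. Adjunction and Lemma 1 give
$$e(V\otimes Q)=\chi(T_{V^\vee}A,\Phi(Q))=\chi(T_{V^\vee}A,j_*\sigma)=EP(\pi,j^*T_Vj_*\sigma).$$
The last term is an elliptic scalar product. Extended linearly in $V$, it vanishes on $I$.

The ring $R(M)$ is finite over $R(\hat G_{ad})$. So the quotient of $R(M)\otimes\mathbb C$ by the ideal in (c) is finite-dimensional. Let $\kappa$ be the determinant of $M$ on the sum of the positive weight spaces of $\xi$ in $\hat{\mathfrak g}$. It is invertible, so in this quotient $\mathbf 1$ is a linear combination of the $\kappa^n$ with $n\geq1$. By (b), $e(\kappa^n)=0$ for $n\geq 1$. Hence $e(\mathbf 1)=0$, contradicting (a). ∎

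Choose $w\in W_F$ with $|w|\neq1$ acting trivially on $\hat G$. Let $h$ be the logarithm of the hyperbolic part of $\lambda(w)\in\hat G(\mathbb C)$.

**Corollary 8.** *Keep the hypotheses of Theorem 7. Let $\xi$ be a cocharacter of $\hat G_{ad}$ commuting with $\lambda$. Suppose that $[d\xi,\hat{\mathfrak g}]$ contains none of the characters $1$, $|\cdot|$, $|\cdot|^{-1}$ of $W_F$. Then $d\xi$ is orthogonal to $h$ for the Killing form.*

The hypothesis implies that $\xi$ is central in $H_\lambda^0$ and acts trivially on $\mathfrak n_\lambda$. The sum of its conjugates under $H_\lambda/H_\lambda^0$ is central in $H_\lambda$ and acts trivially on $\mathfrak n_\lambda$. By Theorem 7, this sum is zero. All the conjugates have the same product with $h$, since $H_\lambda$ fixes $h$. ∎

## 5. Comparison of the two parameters

In this section $G$ is a group of the list.

### 5.1 The case of cuspidal parameters

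**Proposition 9.** *Let $\varphi$ be discrete and trivial on $SL(2,\mathbb C)$, and let $\pi\in\tilde\Pi_\varphi$. Then $\mathrm{std}\,\lambda_\pi\simeq\mathrm{std}\,\varphi$.*

Both sides are semisimple of the same dimension, and $\mathrm{std}\,\varphi$ is multiplicity free. So it suffices to show that each constituent $\rho$ of $\mathrm{std}\,\varphi$ occurs in $\mathrm{std}\,\lambda_\pi$. Suppose that some $\rho$ does not.

By (M4), $\rho|\cdot|\rtimes\pi$ contains a discrete series $\pi_+$ of a larger group $G_+$ of the list. By 2.2,
$$U:=\mathrm{std}\,\lambda_{\pi_+}=\rho|\cdot|\ \oplus\ \mathrm{std}\,\lambda_\pi\ \oplus\ \rho|\cdot|^{-1}.$$
Let $U_+$ be the sum of the isotypic components of type $\rho|\cdot|^{k}$, for integers $k\ge1$. Define $U_-$ in the same way with $k\le-1$. Let $U_0$ be the sum of the other isotypic components.

Since $\rho\simeq\rho^*$, the form on $U$ pairs $U_+$ with $U_-$, and $U_0$ with itself. So $\xi(t)=(t,1,t^{-1})$ on $U_+\oplus U_0\oplus U_-$ is a cocharacter of the derived group of $\hat G_+$. It commutes with $\lambda_{\pi_+}$.

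Because $\rho$ does not occur in $U$, the space $U_0$ contains no $\rho|\cdot|^k$ with $k\in\mathbb Z$. The exponents occurring in $U_+$ and in $U_-$ differ by at least $2$. Hence, for $a\ne b$ in $\{+,0,-\}$, the representation $\mathrm{Hom}(U_a,U_b)$ of $W_E$ contains none of $1$, $|\cdot|$, $|\cdot|^{-1}$.

The space $[d\xi,\hat{\mathfrak g}_+]$ lies in the sum of these representations, so Corollary 8 applies. On the derived algebra, the Killing form is a nonzero multiple of the trace form of $U$. We get $\mathrm{tr}_U(d\xi\cdot h)=0$.

On the other hand, let $m_k$ be the multiplicity of $\rho|\cdot|^k$ in $U$. Since $\rho$ is bounded and $m_1\geq1$,
$$\mathrm{tr}_U(d\xi\cdot h)=2\dim\rho\,\log|w|\sum_{k\ge1}km_k\neq0 .$$
This is a contradiction. ∎

### 5.2 The general case

**Theorem 10.** *Let $\varphi$ be discrete and $\pi\in\tilde\Pi_\varphi$. Then $\lambda_\pi$ is conjugate to $\varphi^{ss}$ or to $(\varphi^\epsilon)^{ss}$.*

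The similitude characters agree, since both are given by the central character. By 2.1 it suffices to prove that $\mathrm{std}\,\lambda_\pi\simeq\mathrm{std}\,\varphi^{ss}$.

It also suffices to prove this for one member of $\tilde\Pi_\varphi$. Indeed, by (M1) and 2.3, $P(\Theta_\pi+\Theta_{\pi^\epsilon})$ is a nonzero multiple of $\Theta_\varphi$. By Lemma 2, $\Theta_\varphi$ then lies in $\mathcal E_{\lambda_\pi}+\mathcal E_{\lambda_\pi^\epsilon}$. No member of $\tilde\Pi_\varphi$ is orthogonal to $\Theta_\varphi$, so every member has parameter $\lambda_\pi$ or $\lambda_\pi^\epsilon$.

We argue by induction on the rank. If $\varphi$ is trivial on $SL(2,\mathbb C)$, we apply Proposition 9. Otherwise, by (M3), we may take $\pi$ non-cuspidal. With the notation of (M2), compatibility with parabolic induction gives
$$\mathrm{std}\,\lambda_\pi=\mathrm{std}\,\lambda_{\pi_0}\oplus\bigoplus_i(\tau_i\oplus\tau_i^*).$$
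The induction hypothesis for $\pi_0$ and (M2) conclude the proof. ∎

The last formula holds for every irreducible $\pi$. Thus $\mathrm{std}\,\lambda_\pi$ is always the extended cuspidal support of $\pi$ in the sense of [Mo, §4].

## 6. Langlands morphism of the stable packets

### 6.1 The classification

**Theorem 11.** *Let $G$ be any inner form of a group $G^*$ of the list. For a discrete parameter $\varphi$, let $\Pi_\varphi(G)$ be the set of discrete series $\pi$ of $G(F)$ with $\lambda_\pi=\varphi^{ss}$.*

*(i) The sets $\Pi_\varphi(G)$ are finite and nonempty. They partition the discrete series as $\varphi$ runs over the $\hat G$-conjugacy classes of discrete parameters.*

*(ii) The virtual character $\sum_{\pi\in\Pi_\varphi(G)}d(\pi)\Theta_\pi$ is stable. These characters form a basis of the stable combinations of discrete series. Those of $G$ and $G^*$ correspond under transfer, up to a nonzero scalar.*

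*(iii) Mœglin's packet $\tilde\Pi_\varphi$ is $\Pi_\varphi(G^*)\cup\Pi_{\varphi^\epsilon}(G^*)$.*

Assertion (iii) follows from Theorem 10 and the injectivity of $\varphi\mapsto\varphi^{ss}$.

Let $\pi$ be a discrete series of $G(F)$. We show that $\lambda_\pi=\varphi^{ss}$ for some discrete $\varphi$. Let $f$ be the transport of $P\Theta_\pi$ to $G^*$. It lies in $\mathcal E_{\lambda_\pi}(G^*)$, by Lemma 2. The function $f+f^\epsilon$ is nonzero, because
$$\gamma(f+f^\epsilon)=2\gamma(\Theta_\pi)\neq0.$$
By (M1), it is a combination of the $\Theta_\varphi$. Theorem 10 and the orthogonality of the spaces $\mathcal E_\lambda$ give the claim. The sets $\Pi_\varphi(G)$ therefore cover the discrete series, and they are disjoint by 2.2.

Now fix $\varphi$ and put $\lambda=\varphi^{ss}$. A tempered representation which is not a discrete series occurs in a representation induced from a discrete series of a proper Levi subgroup. That subgroup is a product of inner forms of general linear groups and of a group of the list. By 2.2 and the previous paragraph, the parameter of such a representation is $\psi^{ss}$, where $\psi$ is bounded and factors through a proper Levi subgroup. So it is not $\lambda$. Hence the characters of $\Pi_\varphi(G)$ form an orthonormal basis of $\mathcal E_\lambda(G)$.

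We next show that $P\mathcal E_\lambda(G)$ has dimension one. By Lemma 2 we may take $G=G^*$. By (M1) and (iii), the stable $\epsilon$-invariant elements of $\mathcal E_\lambda+\mathcal E_{\lambda^\epsilon}$ are the multiples of $\Theta_\varphi$. There are two cases.

*First case: $\lambda^\epsilon\ne\lambda$.* The two components of $\Theta_\varphi$ are stable, by Lemma 2, and they are exchanged by $\epsilon$. So $f\mapsto f+f^\epsilon$ is an isomorphism from $P\mathcal E_\lambda$ onto $\mathbb C\Theta_\varphi$.

*Second case: $\lambda^\epsilon=\lambda$.* Then $\varphi^\epsilon$ is conjugate to $\varphi$. By (M5), $\epsilon$ acts trivially on $\mathcal E_\lambda$. So $P\mathcal E_\lambda=\mathbb C\Theta_\varphi$.

We return to $G$. Let $\Theta=\sum c_\pi\Theta_\pi$ generate $P\mathcal E_\lambda(G)$. It is a nonzero finite combination of members of $\Pi_\varphi(G)$, so this set is not empty. For every $\pi\in\Pi_\varphi(G)$ we have $P\Theta_\pi=\bar c_\pi\Theta/\|\Theta\|^2$. Applying $\gamma$ gives
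$$\gamma(\Theta_\pi)=\bar c_\pi\,\gamma(\Theta)/\|\Theta\|^2 .$$
So $c_\pi$ is a fixed nonzero multiple of $d(\pi)$. In particular no $c_\pi$ vanishes, and $\Pi_\varphi(G)$ is finite.

By Lemma 2, the component in each $\mathcal E_\lambda$ of a stable combination of discrete series is stable. This proves (ii) on the elliptic set. For combinations of elliptic tempered characters, stability and transfer identities extend from the elliptic set to the whole group [A1, Theorems 6.1 and 6.2]. ∎

### 6.2 Other groups of classical type

**Corollary 12.** *Let $G$ be a connected reductive group over $F$ whose simple factors are of type $A$, $B$, $C$ or $D$, triality forms excluded. For every discrete series $\pi$ of $G(F)$ there is a unique class of discrete parameters $\varphi_\pi$ with $\varphi_\pi^{ss}=\lambda_\pi$.*

The group $G_{sc}$ is the derived group of a product $G'$ of Weil restrictions of inner forms of general linear groups and of groups of the list. As in 4.2, there is a discrete series $\pi'$ of $G'(F)$ such that $\lambda_\pi$ and $\lambda_{\pi'}$ have the same image in $\hat G_{ad}\rtimes W_F$. By Theorem 11 and 2.2, $\lambda_{\pi'}$ comes from a discrete parameter.

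The $SL(2,\mathbb C)$ of this parameter lifts to $\hat G_{sc}$, and so gives $\iota:SL(2,\mathbb C)\to\hat G$. Put
$$\varphi_\pi(w,g)=\lambda_\pi(w)\,\iota\big(\mathrm{diag}(|w|^{-1/2},|w|^{1/2})\,g\big).$$
This is a parameter whose adjoint image is discrete. It is bounded because the central character of $\pi$ is unitary. Uniqueness follows from 2.2. ∎

Now take $G=GSp(2n)$. The group $\mathcal X$ of unitary characters of $F^\times$ acts on representations through the similitude character, and it acts on parameters. Fix a discrete parameter $\varphi$ of $Sp(2n)$. The classes of discrete parameters of $G$ lifting $\varphi$ form one orbit of $\mathcal X$. Let $\mathcal X_\varphi$ be the stabilizer.

Using [A2], Xu [Xu, Theorem 4.6] partitions the discrete series of $G(F)$ lying over $\Pi_\varphi(Sp(2n))$ into packets whose sums of characters are stable. These packets also form one orbit of $\mathcal X$, with stabilizer $\mathcal X_\varphi$. His theorem does not say which packet belongs to which lift.

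**Corollary 13.** *Granting Xu's theorem, the map $\pi\mapsto\varphi_\pi$ induces a bijection from the discrete packets of $GSp(2n,F)$ onto the classes of discrete parameters with values in $GSpin(2n+1,\mathbb C)$.*

Let $\pi,\pi'$ be in the same packet. By Lemma 2, the sum of the characters of the members with parameter $\lambda_\pi$ is stable on the elliptic set. By 6.1, its restriction to $Sp(2n,F)$ contains every member of $\Pi_\varphi(Sp(2n))$.

So some member $\pi''$ with parameter $\lambda_\pi$ shares a constituent with $\pi'$ on $Sp(2n,F)$. Then $\pi'=\pi''\otimes\chi$ with $\chi\in\mathcal X$. The character $\chi$ fixes the packet, so it lies in $\mathcal X_\varphi$. Therefore $\varphi_{\pi'}=\varphi_\pi$.

The map is thus constant on packets. Above each $\varphi$, it is an equivariant map between two orbits of $\mathcal X$ with the same stabilizer. So it is a bijection. ∎
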